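\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\newtheorem{recollection}[proposition]{Recollection}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{definition*}{Definition}
\newtheorem*{questions*}{Questions}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
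\newcommand{\cP}{\mathcal{P}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Mag}{Mag}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{On the homology of mapping class groups with a Cantor set of ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the homology of the mapping class group of a finite type surface with a Cantor set $C$ removed. It is the homology of the classifying space of the homeomorphism group of the original surface; in particular,
\[
  H_*\bigl(\Mod(S^2\setminus C);\ZZ\bigr)\cong H_*(BSO(3);\ZZ).
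\]
More generally, the space of tame Cantor sets in a connected manifold of dimension at least two is acyclic. The proof treats the class of a Cantor set as an idempotent in an $\EE_n$-ring, and identifies the complementary smashing localization by testing it on nonunital algebras.

The same method computes the homology of the braided and ribbon Higman--Thompson groups and of the asymptotically rigid mapping class groups of all finite genera. For instance, the braided Thompson group $bV$ is acyclic. We also show that the mapping class group of the blooming Cantor tree is acyclic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Our subject is the contribution of a Cantor set of ends to the homology of a mapping class group. Given an oriented surface $\Sigma$ with compact boundary, let $\Mod(\Sigma)$ be the discrete group of isotopy classes of orientation-preserving homeomorphisms which fix the boundary pointwise. Three questions organize the paper.

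\begin{questions*}
Let $S$ be a connected oriented surface of finite type and $C$ a Cantor set in its interior.
\begin{enumerate}[label=(\Roman*)]
\item What is the homology of $\Mod(S\setminus C)$? In particular, what is it for the \emph{Cantor tree surface} $S^2\setminus C$?
\item What is it for the \emph{blooming Cantor tree}, which has a Cantor set of ends, all accumulated by genus?
\item What is it for the finitely presented relatives of these groups, such as the braided Thompson group $bV$ and the asymptotically rigid subgroup of $\Mod(S\setminus C)$?
\end{enumerate}
\end{questions*}

Calegari and Chen \cite{CC} answered (I) in degree one, and showed that $H_2$ is $\ZZ$ for the plane and $\ZZ/2$ for the sphere. Palmer and Wu \cite{PW} then settled the disk and the plane in all degrees. To our knowledge, the higher homology has remained unknown for the sphere and for every other closed surface.

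We show that the Cantor set contributes nothing: the map $B\Mod(S\setminus C)\to B\Homeo^+_\partial(S)$ has acyclic fibers. This answers (I), and its proof also answers (III). Question (II) yields to a shorter argument of a different kind.

\subsection*{Background and motivation}
Our interest in idempotence and the Eckmann--Hilton argument comes from Stewart's proof of the Blumberg--Hill conjecture \cite{Ste}. That proof determines tensor products of $\mathcal N_\infty$-operads without describing their spaces of operations. It has three ingredients.
\begin{enumerate}[label=(\roman*)]
\item The object of interest is idempotent, by an argument of Eckmann--Hilton type.
\item It therefore defines a smashing localization, so absorbing it is a \emph{property}.
\item The property is recognized by testing on algebras.
\end{enumerate}

Analogous ingredients are available for Cantor sets. Disjoint union makes the space $A$ of tame Cantor sets in $\RR^n$ a nonunital $\EE_n$-space. A Cantor set is the disjoint union of two copies of itself, so its class $e\in\pi_0A$ is idempotent. When $n\geq2$, the Eckmann--Hilton argument makes $e$ central, and the ring spectrum $R=\Sigma^\infty_+(A\sqcup\{\emptyset\})$ splits into two smashing localizations:
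\[
  R\simeq R[e^{-1}]\times R[(1-e)^{-1}].
\]
The first factor comes from the group completion, and it is computable. The second measures the failure of $A$ to absorb $e$, that is, the failure of homological stability. We show that it is the sphere spectrum by testing it on algebras. A product of two elements in a connected algebra is more highly connected than either factor, and every family of Cantor sets is locally such a product.

No complex of arcs appears in this argument. It resembles \cite{Ste} in outline, and uses none of its theorems.

\subsection*{Summary of main results}
Write $\Sph[X]=\Sigma^\infty_+X$, and write $\gamma\colon A\to A^{\gp}$ for the group completion of a nonunital $\EE_n$-space. Our test is the following.

\begin{definition*}
A nonunital $\EE_n$-space $A$ is \emph{decomposable} if, whenever $I$ is a nonunital $\EE_n$-ring spectrum with homotopy concentrated in a single degree $j\geq1$, every map of nonunital $\EE_n$-rings $\Sph[A]\to I$ is null as a map of spectra.
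\end{definition*}

\begin{mainthm}\label{thm:absorb}
Let $2\leq n\leq\infty$, and let $A$ be a nonunital $\EE_n$-space such that the semigroup $\pi_0A$ is a group, with identity $e$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $A$ is decomposable.
\item Multiplication by $e$ is a homology isomorphism $A\to A$.
\item $\gamma\colon A\to A^{\gp}$ is a homology isomorphism.
\end{enumerate}
\end{mainthm}

A Cantor set in a manifold is \emph{tame} if each of its points has a chart in which it lies on a coordinate axis. On a surface this is automatic. Our main theorem holds in every dimension from two on.

\begin{mainthm}\label{thm:cantor}
Let $M$ be a connected topological manifold of dimension at least two, possibly with boundary, and let $C\subset\Int M$ be a tame Cantor set. Let $G\subset\Homeo(M)$ be a subgroup containing all homeomorphisms with compact support in $\Int M$, and let $G_C$ be the setwise stabilizer of $C$. Then $BG_C\to BG$ has acyclic homotopy fiber. In particular, it is a homology isomorphism for every local coefficient system on $BG$.
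\end{mainthm}

\begin{maincor}\label{cor:surfaces}
For $S$ a connected oriented surface of finite type, $B\Mod(S\setminus C)\to B\Homeo^+_\partial(S)$ has acyclic homotopy fiber. In particular:
\begin{enumerate}
\item $H_*(\Mod(S^2\setminus C))\cong H_*(BSO(3))$, and $H^*(\Mod(S^2\setminus C))\cong\ZZ[W_3,p_1]/(2W_3)$.
\item If $\chi(S)<0$, then $\Mod(S\setminus C)\to\Mod(S)$ has acyclic kernel, so it is a homology isomorphism.
\end{enumerate}
\end{maincor}

In infinite genus the answer is different. Write $\Sigma^\circ$ for the complement in $\Sigma$ of the interior of a closed disk.

\begin{mainthm}\label{thm:blooming}
Let $\Sigma$ be a connected oriented surface of infinite genus without boundary. Then $\Mod(\Sigma^\circ)\to\Mod(\Sigma)$ is a homology isomorphism. In particular, the mapping class group of the blooming Cantor tree is acyclic.
\end{mainthm}

We turn to (III). For $d\geq2$ and $r\geq1$, let $bV_{d,r}$ be the braided Higman--Thompson group, and let $rV_{d,r}$ be its oriented ribbon version, in which strands carry full twists. Let $\mathsf M_k=S^k\cup_{d-1}e^{k+1}$ be the Moore space, and let $\Omega^2_0$ denote the base component of a double loop space.

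\begin{mainthm}\label{thm:braided}
There are isomorphisms
\[
  H_*(bV_{d,r})\cong H_*(\Omega^2_0\,\mathsf M_2),\qquad
  H_*(rV_{d,r})\cong H_*\bigl(\Omega^2_0(\mathsf M_2\vee\mathsf M_3)\bigr).
\]
In particular, $bV=bV_{2,1}$ and $rV_{2,1}$ are acyclic, and all of these groups are rationally acyclic.
\end{mainthm}

Finally, for $S$ compact, let $\cB(S)\subset\Mod(S\setminus C)$ be the asymptotically rigid mapping class group. The group $\cB(S^2)$ is Funar and Kapoudjian's universal mapping class group of genus zero \cite{FK}.

\begin{mainthm}\label{thm:asymptotic}
For $S$ a compact connected oriented surface, there is a map $B\cB(S)\to B\Diff^+_\partial(S)$ with acyclic homotopy fiber. In particular, $H_*(\cB(S^2))\cong H_*(BSO(3))$, and $H_*(\cB(S))\cong H_*(\Mod(S))$ when $\chi(S)<0$.
\end{mainthm}

\subsection*{Relationship to the literature}
The closest earlier work is \cite{PW}. Palmer and Wu prove acyclicity for a class of one-holed surfaces which includes the disk minus a Cantor set and the one-holed blooming Cantor tree. They combine a homological stability theorem with Mather's infinite repetition trick \cite{Mat}. We keep Mather's trick and replace the stability theorem by Theorem~\ref{thm:absorb}. Thus the disk and plane cases of Corollary~\ref{cor:surfaces} are theirs, with a new proof. Theorem~\ref{thm:blooming} does not use Theorem~\ref{thm:absorb}: its first sentence rests on Harer stability, and its second on \cite{PW}.

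Szymik and Wahl \cite{SzW} computed the homology of the Higman--Thompson groups, and Li \cite{Li} extended this to a large class of topological full groups. Theorem~\ref{thm:braided} is the braided analogue of \cite{SzW}. The groups go back to Brin and Dehornoy \cite{Bri,Deh}; see \cite{AC,SkW} for general $d$ and $r$. Skipper and Wu \cite{SkW} proved homological stability in $r$ for the ribbon groups. Aramayona and Funar \cite{AF} proved the last isomorphism of Theorem~\ref{thm:asymptotic} for closed surfaces in a range of degrees depending on the genus. Stable homology computations for related groups appear in \cite{ABFPW}.

Several of our tools have well-known sources. The description of Thompson-like groups by operads and universal properties is due to Fiore--Leinster and Thumann \cite{FL,Thu}. Decomposability is a vanishing condition on derived indecomposables, whose control over homological stability is the theme of Galatius, Kupers and Randal-Williams \cite{GKRW}. Randal-Williams \cite{RW} has also treated stable homology as a localization. Our passage from disks to manifolds follows Lurie's treatment of the Ran space \cite[\S5.5]{HA}.

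\subsection*{Notation and conventions}
We use the language of \cite{HA}. In particular, colimits of spaces are homotopy colimits.
\begin{itemize}
\item Homology has integer coefficients. A space is \emph{acyclic} if it has the homology of a point.
\item A spectrum is \emph{$j$-connective} if its homotopy groups vanish below degree $j$.
\item A \emph{nonunital} algebra over an operad is an algebra over its part of positive arity.
\item Manifolds are second countable, and have no boundary unless we say so. A \emph{disk} in an $n$-manifold is an open subset homeomorphic to $\RR^n$.
\item Homeomorphism groups carry the compact-open topology, and diffeomorphism groups the weak $C^\infty$ topology. We form their classifying spaces and quotients after applying $\Sing$.
\end{itemize}

\section{Idempotents in nonunital $\EE_n$-spaces}
Section~\ref{sec:recall} collects the facts about $\EE_n$-rings that we need, and Section~\ref{sec:smashing} proves Theorem~\ref{thm:absorb}. In Section~\ref{sec:descent} we prepare the passage from disks to general manifolds.

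\subsection{Recollections on $\EE_n$-rings and group completion}\label{sec:recall}
Fix $2\leq n\leq\infty$.

\begin{recollection}\label{rec:localize}
Let $R$ be an $\EE_n$-ring. By the Eckmann--Hilton argument, $\pi_*R$ is graded-commutative. Given an idempotent $u\in\pi_0R$, there is a map of $\EE_n$-rings $R\to R[u^{-1}]$ which induces the projection $\pi_*R\to u\,\pi_*R$. It is initial among maps of $\EE_n$-rings carrying $u$ to $1$. This is a case of \'etale rigidity \cite[\S7.5.4]{HA}. We have $R\simeq R[u^{-1}]\times R[(1-u)^{-1}]$, and base change to either factor is a smashing localization of $R$-modules.
\end{recollection}

\begin{recollection}\label{rec:augment}
Taking the fiber of the augmentation is an equivalence from $\EE_n$-rings augmented over $\Sph$ to nonunital $\EE_n$-rings \cite[Prop.~5.4.4.10]{HA}. If $I$ is a connective nonunital $\EE_n$-ring, then each truncation $I\to\tau_{\leq j}I$ is a map of nonunital $\EE_n$-rings \cite[Prop.~2.2.1.9, Ex.~2.2.1.10]{HA}.
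\end{recollection}

\begin{recollection}\label{rec:gp}
Given a nonunital $\EE_n$-space $A$, let $A^+=A\sqcup\{1\}$ be its unitalization and put $A^{\gp}=\Omega B(A^+)$. The ring $H_*(A^{\gp})$ is the localization of $H_*(A^+)$ at $\pi_0A$ \cite{MS}. For finite $n$, let $B^n$ be left adjoint to the functor $\Omega^n$ from pointed spaces to nonunital $\EE_n$-spaces. Then $A^{\gp}\simeq\Omega^nB^nA$ (\cite{May}, \cite[\S5.2.6]{HA}).
\end{recollection}

\subsection{The complementary smashing localization}\label{sec:smashing}
\begin{proof}[Proof of Theorem~\ref{thm:absorb}]
(b)$\iff$(c). Every element of $\pi_0A$ divides $e$, so inverting $\pi_0A$ is the same as inverting the idempotent $e$. Hence $H_*(A^{\gp})\cong eH_*(A^+)=eH_*(A)$, and $\gamma_*$ is the projection $H_*(A)\to eH_*(A)$. This is bijective exactly when multiplication by $e$ is.

(a)$\implies$(b). Let $R=\Sph[A^+]$, with the augmentation $\varepsilon\colon R\to\Sph$ whose fiber is $\Sph[A]$. Put $Q=R[(1-e)^{-1}]$. Since $\varepsilon(e)=0$, Recollection~\ref{rec:localize} factors $\varepsilon$ through a map of $\EE_n$-rings $Q\to\Sph$. Let $I$ be its fiber, so that $Q\simeq\Sph\oplus I$ as spectra. We obtain a map of nonunital $\EE_n$-rings
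\[
  f\colon\Sph[A]\longrightarrow I.
\]
It is surjective on homotopy groups, because $R\to Q$ is.

We have $(1-e)a=0$ for all $a\in\pi_0A$. Therefore $\pi_0Q=(1-e)\ZZ[\pi_0A^+]\cong\ZZ$, and $I$ is $1$-connective. Suppose that $I\neq0$, and let $j\geq1$ be minimal with $\pi_jI\neq0$. The composite $\Sph[A]\to I\to\tau_{\leq j}I$ is a map of nonunital $\EE_n$-rings, so it is null by (a). But it is surjective on $\pi_j$, which is a contradiction.

Thus $I=0$. For $a\in\pi_*\Sph[A]$ we get $(1-e)a=f_*(a)=0$. So multiplication by $e$ is an equivalence of $\Sph[A]$, which gives (b).

(b)$\implies$(a). Let $f\colon\Sph[A]\to I$ be a map of nonunital $\EE_n$-rings with $\pi_0I=0$. Multiplication by $e$ is an equivalence of $\Sph[A]$. Its composite with $f$ factors through multiplication by $f(e)=0$, so $f$ is null.
\end{proof}

\subsection{Descent along systems of disks}\label{sec:descent}
We use Lurie's form of the Seifert--van Kampen theorem.

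\begin{recollection}[{\cite[Thm.~A.3.1]{HA}}]\label{rec:svk}
Let $Y$ be a topological space, and let $p\mapsto Y_p$ be an order-preserving map from a poset to the open subsets of $Y$. Suppose that $\{p\mid y\in Y_p\}$ is weakly contractible for every $y\in Y$. Then $\colim_p\Sing Y_p\to\Sing Y$ is an equivalence.
\end{recollection}

\begin{definition}
Let $U$ be a manifold and $m\geq1$. A \emph{disk system} $D\subset U$ is a finite disjoint union of disks $D_i$. Let $\cD_m(U)$ be the poset of disk systems with at least $m$ components, where $D\leq D'$ means that $D\subset D'$ and $\pi_0D\to\pi_0D'$ is surjective. We say that $D$ \emph{encloses} a subset $X$ if $X\subset D$ and every $D_i$ meets $X$.
\end{definition}

If $D$ encloses $X$ and $D\leq D'$, then $D'$ encloses $X$.

\begin{lemma}\label{lem:cofiltered}
Suppose that $X\subset U$ is a disjoint union of $m$ nonempty compact sets and has a neighborhood basis of disk systems. Then the elements of $\cD_m(U)$ enclosing $X$ form a cofiltered poset, which is therefore weakly contractible.
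\end{lemma}
\begin{proof}
Take finitely many such elements, possibly none, and disjoint open neighborhoods $W_1,\dots,W_m$ of the $m$ compact sets. Choose a disk system containing $X$ which lies in $\bigcup W_i$ and in each given element. Discard the components which miss $X$. The result encloses $X$, has at least $m$ components, and is a lower bound for the given elements.
\end{proof}

\begin{lemma}\label{lem:global}
If $U$ is connected, then $\cD_1(U)$ is weakly contractible. Hence the colimit of any diagram of acyclic spaces indexed by $\cD_1(U)$ is acyclic.
\end{lemma}
\begin{proof}
Let $\Ran(U)$ be the space of nonempty finite subsets of $U$. The Ran space of a connected manifold is weakly contractible \cite[Thm.~5.5.1.6]{HA}. The finite sets enclosed by $D$ form an open subset homeomorphic to $\prod_i\Ran(D_i)$, which is weakly contractible. Recollection~\ref{rec:svk} and Lemma~\ref{lem:cofiltered} now give $|\cD_1(U)|\simeq\Ran(U)\simeq *$. The second claim follows because colimits preserve homology isomorphisms.
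\end{proof}

\section{Spaces of Cantor sets}
Throughout this section, $n\geq2$. In Section~\ref{sec:families} we define the space of tame Cantor sets in an $n$-manifold and prove that it satisfies descent. We apply Theorem~\ref{thm:absorb} to it in Section~\ref{sec:local}, and answer (I) in Section~\ref{sec:main}. Section~\ref{sec:genus} answers (II).

\subsection{Families of tame Cantor sets}\label{sec:families}
Tameness is a local condition. It passes to nonempty clopen subsets and to finite disjoint unions, and it is unaffected by replacing the manifold with an open neighborhood. Every Cantor set in a surface is tame \cite[Ch.~13]{Moi}. The next lemma is classical.

\begin{lemma}\label{lem:tame}
A tame Cantor set in an $n$-manifold $U$ has a neighborhood basis of disk systems. If $U$ is connected, any two tame Cantor sets in $U$ differ by a compactly supported homeomorphism.
\end{lemma}
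\begin{proof}
Partition the Cantor set $X$ into finitely many clopen pieces, each lying on the axis of a chart. A compact totally disconnected subset of the axis has arbitrarily small neighborhoods which are finite disjoint unions of boxes. This proves the first claim. It also gives open embeddings $f_1,\dots,f_k\colon\RR^n\to U$ with disjoint images such that $X$ lies in $\bigcup_jf_j\bigl((-1,1)\times0\bigr)$.

Fix one chart of $U$. We use the topological disk theorem, a consequence of the annulus theorem and its low-dimensional cases \cite{Moi,Kir,Qui}. After precomposing some $f_j$ with a reflection fixing the axis, it gives a compactly supported homeomorphism $h$ such that the $hf_j$ restrict on the closed unit ball to affine embeddings along the axis of the fixed chart. So we may assume that $X$ lies on that axis. Any two Cantor sets in $\RR$ differ by a compactly supported homeomorphism of $\RR$, and this extends to a compactly supported homeomorphism of $\RR^n$.
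\end{proof}

\begin{recollection}[Isotopy extension; {\cite{EK}, \cite[\S6]{Sie}}]\label{rec:isotopy}
Let $f_t\colon W\to V$, for $t\in\Delta^q$, be a continuous family of open embeddings of $n$-manifolds. Let $X\subset W$ be compact, and let $0$ be a vertex of $\Delta^q$. Then there is a continuous family of homeomorphisms $k_t$ of $V$, supported in one compact set, with $k_tf_0=f_t$ on $X$.
\end{recollection}

\begin{construction}
Let $U$ be a connected $n$-manifold. Define a simplicial set $\cC(U)$ whose $q$-simplices are the families of subsets $(X_t)_{t\in\Delta^q}$ of the form $X_t=h_t(X)$, where $X$ is a tame Cantor set and $h\colon\Delta^q\to\Homeo(U)$ is continuous. The pair $(h,X)$ is not part of the data.
\end{construction}

\begin{lemma}\label{lem:families}
Let $U$ and $V$ be connected $n$-manifolds.
\begin{enumerate}
\item Let $(X_t)$ be a simplex of $\cC(U)$, let $W\subset U$ be an open set containing every $X_t$, and let $f_t\colon W\to V$ be a continuous family of open embeddings. Then $f_t(X_t)=k_t(Y)$ for a tame Cantor set $Y\subset V$ and a continuous family of homeomorphisms $k_t$ supported in one compact set.
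\item Open embeddings induce maps $\cC(U)\to\cC(V)$, and isotopic embeddings induce homotopic maps. An inclusion of disks induces an equivalence.
\item Given $D\in\cD_1(U)$, union identifies $\prod_i\cC(D_i)$ with the subcomplex of $\cC(U)$ of families all of whose members are enclosed by $D$.
\item In the setting of Theorem~\ref{thm:cantor}, the map $g\mapsto g(C)$ gives an isomorphism $\Sing G/\Sing G_C\cong\cC(\Int M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write $X_t=h_t(X)$. By compactness, $X$ has an open neighborhood $W_0$ with $h_t(W_0)\subset W$ for all $t$. Apply Recollection~\ref{rec:isotopy} to $f_th_t\colon W_0\to V$.

The first sentence of (2) follows from (1). The second follows because every open embedding $\RR^n\to\RR^n$ is isotopic to a homeomorphism \cite{Kis}.

For (3), suppose that each $h_t(X)$ is enclosed by $D$. The nonempty clopen subset $X\cap h_t^{-1}(D_i)$ of $X$ is locally constant in $t$, hence constant. So $(h_t(X)\cap D_i)$ is a simplex of $\cC(U)$, and by (1) it is a simplex of $\cC(D_i)$. Conversely, (1) realizes simplices of the $\cC(D_i)$ by compactly supported families, and these assemble to a family of homeomorphisms of $U$.

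The map in (4) is injective by the definition of $G_C$. It is surjective by (1) and Lemma~\ref{lem:tame}.
\end{proof}

\begin{proposition}\label{prop:descent}
For every connected $n$-manifold $U$ and every $m\geq1$, union induces an equivalence
\[
  \colim_{D\in\cD_m(U)}\ \prod_i\cC(D_i)\xrightarrow{\ \sim\ }\cC(U).
\]
\end{proposition}
\begin{proof}
Fix a tame Cantor set $C\subset U$, and let $G=\Homeo(U)$. Given $D\in\cD_m(U)$, let $G(D)$ be the set of $g$ such that $D$ encloses $g(C)$. It is open and invariant under right multiplication by $G_C$. By Lemmas~\ref{lem:cofiltered} and \ref{lem:tame}, Recollection~\ref{rec:svk} applies and gives an equivalence
\[
  \colim_D\Sing G(D)\xrightarrow{\ \sim\ }\Sing G
\]
which is equivariant for $\Sing G_C$. This simplicial group acts freely on every term, so the quotients are homotopy quotients, and they commute with the colimit. Parts (3) and (4) of Lemma~\ref{lem:families} identify them.
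\end{proof}

\subsection{The local calculation}\label{sec:local}
The assignment $D\mapsto\cC(D)$, with the union maps, is a nonunital algebra over the colored operad of disks in $\RR^n$ and disjoint inclusions. It is locally constant by Lemma~\ref{lem:families}(2). Restriction identifies nonunital $\EE_n$-algebras with locally constant algebras of this kind \cite[5.4.5.9, 5.4.5.15]{HA}. Thus
\[
  A:=\cC(\RR^n)
\]
is a nonunital $\EE_n$-space. It is connected, by Lemma~\ref{lem:tame} and the Alexander trick.

\begin{lemma}\label{lem:cantor-dec}
$A$ is decomposable.
\end{lemma}
\begin{proof}
Let $f\colon\Sph[A]\to I$ be a map of nonunital $\EE_n$-rings, with $I$ concentrated in degree $j\geq1$. Regard $I$ as a locally constant algebra over the operad of disks. Then $f$ gives a commutative square
\[
\begin{array}{ccc}
\displaystyle\colim_{D\in\cD_2(\RR^n)}\bigotimes_i\Sph[\cC(D_i)] & \longrightarrow & \displaystyle\colim_{D\in\cD_2(\RR^n)}\bigotimes_i I(D_i)\\
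\big\downarrow & & \big\downarrow\\[2pt]
\Sph[A] & \xrightarrow{\ f\ } & I.
\end{array}
\]
The left map is an equivalence by Proposition~\ref{prop:descent}. Each tensor product on the right has at least two factors, so the upper right corner is $2j$-connective. Since $2j>j$, the right map is null. Hence so is $f$.
\end{proof}

It remains to compute the group completion. Here we use Mather's trick.

\begin{lemma}\label{lem:swindle}
The map $\gamma\colon A\to A^{\gp}$ is nullhomotopic.
\end{lemma}
\begin{proof}
Let $\lambda(x)=x/2$. Let $B$ be the open ball of radius $1/10$ about $(1,0,\dots,0)$, and let $W$ be the open ball of radius $3/2$ about $0$. The balls $\lambda^jB$, for $j\geq0$, are disjoint and lie in $W$. Moreover $B$ is disjoint from $\lambda W$. Given a tame Cantor set $X\subset B$, put
\[
  s(X)=\{0\}\cup\bigcup_{j\geq0}\lambda^j(X).
\]

We check that this defines a simplicial map $s\colon\cC(B)\to\cC(W)$. Fix a Cantor set $X_0\subset B$ on the first axis. Then $s(X_0)$ is a Cantor set on that axis, so it is tame. By Lemmas~\ref{lem:tame} and \ref{lem:families}(1), any simplex of $\cC(B)$ has the form $(h_t(X_0))$ with the $h_t$ supported in one compact subset of $B$. Let $\hat h_t$ be $\lambda^jh_t\lambda^{-j}$ on $\lambda^jB$ and the identity elsewhere. The balls $\lambda^jB$ shrink to $0$, so $\hat h_t$ is a continuous family of homeomorphisms of $W$. We have $s(h_t(X_0))=\hat h_t(s(X_0))$, as required.

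Let $\iota\colon\cC(B)\to A$ be the inclusion, which is an equivalence. Let $\sigma\colon\cC(B)\to A$ be induced by $s$. We have
\[
  s(X)=X\sqcup\lambda(s(X)),\qquad X\subset B,\quad\lambda(s(X))\subset\lambda W.
\]
The embedding $\lambda\colon W\to\RR^n$ is isotopic to the inclusion, and the space $\EE_n(2)$ is connected. Hence $\sigma\simeq\iota\cdot\sigma$. It follows that $[\gamma\sigma]=[\gamma\iota]\cdot[\gamma\sigma]$ in the group $[\cC(B),A^{\gp}]$, so $[\gamma\iota]$ is trivial.
\end{proof}

\begin{proposition}\label{prop:local}
$\cC(\RR^n)$ is acyclic.
\end{proposition}
\begin{proof}
The map $\gamma$ is a homology isomorphism by Theorem~\ref{thm:absorb} and Lemma~\ref{lem:cantor-dec}. It is null by Lemma~\ref{lem:swindle}.
\end{proof}

\begin{remark}
It follows that $\Sph[A^+]\simeq\Sph\times\Sph$ as $\EE_n$-rings. So a map from $\Sph[A^+]$ to an $\EE_n$-ring $R$ is merely an idempotent of $\pi_0R$. In the spirit of \cite{Ste}, all of the structure carried by Cantor sets collapses to a property of one element.
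\end{remark}

\subsection{The proof of the main theorem}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:cantor}]
By Lemma~\ref{lem:families}(4), the homotopy fiber of $BG_C\to BG$ is $\cC(\Int M)$. By Proposition~\ref{prop:descent}, this is a colimit over $\cD_1(\Int M)$ of finite products of copies of $\cC(\RR^n)$. These products are acyclic by Proposition~\ref{prop:local}, so Lemma~\ref{lem:global} applies. The last sentence of the theorem follows from the Serre spectral sequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
Take $G=\Homeo^+_\partial(S)$. A homeomorphism of $S\setminus C$ extends uniquely to the end compactification, and it preserves the set $C$ of non-isolated ends. This identifies $G_C$ with $\Homeo^+_\partial(S\setminus C)$ as a topological group. The identity component of the latter is contractible \cite{Yag}, so $BG_C\simeq B\Mod(S\setminus C)$. Now apply Theorem~\ref{thm:cantor}.

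For (1), use Kneser's equivalence $\Homeo^+(S^2)\simeq SO(3)$. For (2), use that $G$ has contractible components when $\chi(S)<0$ \cite{Ham,Yag}.
\end{proof}

\subsection{Infinite genus}\label{sec:genus}
In this subsection we work smoothly, which does not change mapping class groups. Let $\Emb(k,U)$ be the space of orientation-preserving smooth embeddings of $k\times D^2$ into the interior of an oriented surface $U$.

We use Harer stability \cite{Har} in the following form. There is a function $c(g)\to\infty$ such that, for every compact connected oriented surface $K$ with nonempty boundary and genus at least $g$, the relative homology of $B\Diff_\partial(K^\circ)\to B\Diff_\partial(K)$ vanishes in degrees at most $c(g)$.

\begin{proof}[Proof of Theorem~\ref{thm:blooming}]
Let $G=\Diff^+(\Sigma)$. The groups $G$ and $\Diff_\partial(\Sigma^\circ)$ have contractible components \cite{Yag2}. By isotopy extension, the map in question is therefore modelled by $\Emb(1,\Sigma)_{hG}\to BG$.

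Fix $g$. Let $X_q$ be the space of chains $K_0\subset\dots\subset K_q$ of compact connected subsurfaces of $\Sigma$ of genus at least $g$, each lying in the interior of the next. Let $Y_q$ be the space of such chains together with a point of $\Emb(1,K_0)$. These form semisimplicial $G$-spaces, with a map $Y_\bullet\to X_\bullet$.

We claim that $|Y_\bullet|\to\Emb(1,\Sigma)$ and $|X_\bullet|\to *$ are equivalences. Choose an exhaustion $L_1\subset L_2\subset\cdots$ of $\Sigma$ by subsurfaces of the same kind. Let $Y^j_\bullet$ be the part of $Y_\bullet$ lying in $\Int L_j$. Appending $L_j$ to a chain gives a homotopy from the inclusion $|Y^j_\bullet|\to|Y^{j+1}_\bullet|$ to the composite
\[
  |Y^j_\bullet|\longrightarrow\Emb(1,L_j)\xrightarrow{\ \phi\mapsto(L_j,\phi)\ }|Y^{j+1}_\bullet|.
\]
The second map lifts the inclusion $\Emb(1,L_j)\to\Emb(1,L_{j+1})$. So the two sequences interleave, and their colimits agree. The same argument works for $X_\bullet$.

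Now we take homotopy orbits. By isotopy extension, $(X_q)_{hG}$ is the disjoint union of the spaces $BH$, where $H$ runs over the stabilizers of representatives of the orbits of chains. Over $BH$, the space $(Y_q)_{hG}$ is $\Emb(1,K_0)_{hH}$. Let $N\subset H$ be the normal subgroup of diffeomorphisms supported in $K_0$. Then $\Emb(1,K_0)_{hH}\to BH$ is a map over $B(H/N)$, and the map of fibers is
\[
  B\Diff_\partial(K_0^\circ)\simeq\Emb(1,K_0)_{hN}\longrightarrow BN\simeq B\Diff_\partial(K_0).
\]
The surface $K_0$ has nonempty boundary, since $\Sigma$ is connected and noncompact. By Harer stability and the relative Serre spectral sequence, $(Y_q)_{hG}\to(X_q)_{hG}$ has no relative homology in degrees at most $c(g)$. This property passes to realizations, so it holds for $\Emb(1,\Sigma)_{hG}\to BG$. As $g$ was arbitrary, the first claim follows.

The mapping class group of the one-holed blooming Cantor tree is acyclic \cite{PW}, which gives the second claim.
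\end{proof}

\section{Corollaries for Thompson-like groups}
We now answer (III). Section~\ref{sec:forests} presents classifying spaces of the relevant groups as colimits over forests. In Section~\ref{sec:braided} we apply Theorem~\ref{thm:absorb} to these, and in Section~\ref{sec:asymptotic} we pass to surfaces. Section~\ref{sec:failure} shows that the hypotheses of Theorem~\ref{thm:absorb} are needed.

\subsection{Recollections on forests and fractions}\label{sec:forests}
Fix $d\geq2$. Let $\cF$ be the category whose objects are nonempty finite sets, and whose morphisms $k\to l$ are forests of planar $d$-ary trees with roots labelled by $k$ and leaves labelled by $l$. Trivial trees are allowed, and composition is grafting. Given a functor $N$ from $\cF$ to spaces, put
\[
  T(N)=\colim_{\cF}N.
\]

\begin{lemma}\label{lem:fractions}
Suppose that each $N(k)$ is connected and aspherical. Then $T(N)$ has $d-1$ components, indexed by $|k|$ modulo $d-1$, and each is aspherical. The fundamental group at $p\in N(r)$ is the group of triples $(F_-,\beta,F_+)$ modulo simultaneous expansion, where $F_\pm\colon r\to l$ are forests and $\beta$ is a homotopy class of paths from $F_+p$ to $F_-p$ in $N(l)$.
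\end{lemma}
\begin{proof}
By \cite{Tho}, $T(N)$ is the nerve of the Grothendieck construction $\cG$ of the fundamental groupoids of the $N(k)$. Two forests with the same roots have a common expansion. Moreover, $fu=gu$ implies $f=g$ in $\cF$. Both properties lift to $\cG$, since every arrow of $\cG$ is cocartesian over $\cF$. So $\cG$ has a calculus of fractions, and its nerve is equivalent to that of its groupoid of fractions \cite[\S7]{DK}. The description of the components and the vertex groups follows.
\end{proof}

\begin{construction}\label{con:groups}
Let $\cP$ be the little disks operad $\EE_2$ or the framed little disks operad $\EE_2^{\fr}$. We take the little disks to have disjoint closures. Fix $\mu\in\cP(d)$, a row of unrotated disks. Substituting $\mu$ at each vertex of a forest makes $k\mapsto\cP(k)$ a functor on $\cF$.

The space $\cP(k)$ classifies the pure braid group or the pure ribbon braid group, and expansion acts by cabling. So the triples of Lemma~\ref{lem:fractions} are the braided or ribbon forest diagrams which define $bV_{d,r}$ and $rV_{d,r}$ \cite{Bri,SkW,Thu}. Hence
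\[
  T(\EE_2)\simeq\coprod_{r=1}^{d-1}B(bV_{d,r}),\qquad
  T(\EE_2^{\fr})\simeq\coprod_{r=1}^{d-1}B(rV_{d,r}),
\]
and each group depends only on $r$ modulo $d-1$, up to isomorphism.

Now let $d=2$, let $S$ be a compact connected oriented surface, and put $G=\Diff^+_\partial(S)$. Precomposition with $\mu$ makes $\Emb(-,S)$ a functor from $\cF$ to $G$-spaces. For $k$ nonempty, $\Emb(k,S)_{hG}$ is the classifying space of the mapping class group of $S$ with $|k|$ disks removed \cite{ES}. Expansion glues on pairs of pants.

A triple is now an isotopy class of diffeomorphisms between two compact subsurfaces of $S\setminus C$, each obtained by finitely many such gluings, which respects the parametrizations of the boundary circles. Extending it rigidly over the complement gives an asymptotically rigid mapping class. This is the usual description of $\cB(S)$ \cite{FK,AF,ABFPW}. Hence
\begin{equation}\label{eq:asymptotic}
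  B\cB(S)\simeq T\bigl(\Emb(-,S)_{hG}\bigr)\simeq T\bigl(\Emb(-,S)\bigr)_{hG}.
\end{equation}
\end{construction}

\subsection{Braided and ribbon Higman--Thompson groups}\label{sec:braided}
Put $L=\cP(1)$. Up to homotopy, this is a point or a circle, and $\cP(k)\simeq\EE_2(k)\times L^k$. Write $\Free$ for the free nonunital $\EE_2$-space functor. Let $\psi$ be the endomorphism of $\Free(L)$ which extends
\[
  L\xrightarrow{\ \ell\mapsto\ell\circ\mu\ }\cP(d)\simeq\EE_2(d)\times L^d\longrightarrow\Free(L).
\]

\begin{lemma}\label{lem:presentation}
$T(\cP)$ is the coequalizer, in nonunital $\EE_2$-spaces, of $\id,\psi\colon\Free(L)\to\Free(L)$.
\end{lemma}
\begin{proof}
Let $\Mag$ be the free operad on one $d$-ary operation, so that a $\Mag$-algebra is a space $Y$ with a map $Y^d\to Y$. The category $\cF^{\mathrm{op}}$ is the nonempty part of its symmetric monoidal envelope, and $\mu$ defines a map $\Mag\to\cP$. The colimit formula for operadic left Kan extension \cite[\S3.1.3]{HA} identifies $T(\cP)$ with the nonunital $\cP$-algebra induced from the one-point $\Mag$-algebra.

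Thus a map from $T(\cP)$ to a nonunital $\cP$-algebra $Y$ is a point $y\in Y$ together with a path from $y$ to $\mu(y,\dots,y)$. Equivalently, $T(\cP)$ is the coequalizer of two endomorphisms of the free nonunital $\cP$-algebra on a point: the identity, and the map which sends the generator to $\mu$.

Such a coequalizer is the realization of a simplicial object whose terms are finite coproducts of that free algebra. The forgetful functor to nonunital $\EE_2$-spaces preserves realizations. It carries the free $\cP$-algebra on $Y$ to $\Free(L\times Y)$, so it also preserves these coproducts. It therefore preserves the coequalizer.
\end{proof}

\begin{lemma}\label{lem:forest-dec}
$T(\cP)$ is decomposable, and $\pi_0T(\cP)\cong\ZZ/(d-1)$ is a group.
\end{lemma}
\begin{proof}
The semigroup $\pi_0T(\cP)$ is generated by one element $x$ subject to $x^d=x$. This is a cyclic group of order $d-1$.

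Let $I$ be a nonunital $\EE_2$-ring concentrated in degree $j\geq1$. By Lemma~\ref{lem:presentation}, the space of ring maps $\Sph[T(\cP)]\to I$ is the equalizer of the identity and a self-map $\varphi$ of $\Map(\Sph[L],I)$. Here $\varphi(b)$ is the composite
\[
  \Sph[L]\longrightarrow\Sph[\EE_2(d)]\otimes\Sph[L]^{\otimes d}
  \xrightarrow{\ 1\otimes b^{\otimes d}\ }\Sph[\EE_2(d)]\otimes I^{\otimes d}\longrightarrow I.
\]
The last map does not depend on $b$. It is null because its source is $dj$-connective. So $\varphi$ is homotopic to a constant map, and the equalizer is contractible. Every ring map is therefore homotopic to the zero map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:braided}]
By Theorem~\ref{thm:absorb} and Lemma~\ref{lem:forest-dec}, the map $T(\cP)\to\Omega^2B^2T(\cP)$ is a homology isomorphism. All components of the target are equivalent, so it remains to compute $B^2T(\cP)$.

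By Lemma~\ref{lem:presentation}, $\Map_*(B^2T(\cP),Z)$ is the equalizer of two natural self-maps of the loop space $\Map_*(\Sigma^2L_+,Z)$. This is the fiber of their difference. Hence $B^2T(\cP)$ is the cofiber of the self-map of $\Sigma^2L_+$ adjoint to
\[
  L\longrightarrow\Omega^2\Sigma^2L_+,\qquad\ell\longmapsto\psi(\ell)\cdot\ell^{-1}.
\]
When $L$ is a point, this is the self-map of $S^2$ of degree $d-1$, and its cofiber is $\mathsf M_2$.

When $L=S^1$, we have $\Sigma^2L_+\simeq S^2\vee S^3$, with inclusions $\iota_2$ and $\iota_3$. The loop $\psi|_L$ lies in the component $d\iota_2$, and it is the full twist of $d$ ribbons. As a ribbon braid, it is a product of $d(d-1)$ elementary crossings and one twist of each ribbon. Consider the homomorphism from the ribbon braid group to the abelian group $\pi_3(S^2\vee S^3)$. It sends each twist to $\iota_3$. The elementary crossings are conjugate and come from $\Free(*)$, so it sends them all to one class $\theta\in\pi_3(S^2)$. Our self-map therefore has components
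\[
  (d-1)\iota_2\qquad\text{and}\qquad d(d-1)\theta+d\iota_3-\iota_3=(d-1)(\iota_3+d\theta).
\]
The map $(\iota_2,\iota_3+d\theta)$ is a self-equivalence of $S^2\vee S^3$, so the cofiber is $\mathsf M_2\vee\mathsf M_3$.

Finally, these Moore spaces are simply connected and rationally trivial, and they are contractible when $d=2$.
\end{proof}

\begin{remark}
The same proof with $\cP=\EE_\infty$ recovers the theorem of Szymik and Wahl, that $H_*(V_{d,r})\cong H_*(\Omega^\infty_0\,\Sph/(d-1))$.
\end{remark}

\subsection{Asymptotically rigid mapping class groups}\label{sec:asymptotic}
\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
Take $d=2$ and put $U=\Int S$. By \eqref{eq:asymptotic}, it suffices to show that $T(\Emb(-,U))$ is acyclic.

Given $D\in\cD_1(U)$, let $E_D(k)\subset\Emb(k,U)$ be the open set of embeddings whose image is enclosed by $D$. This defines a subfunctor $E_D$ of $\Emb(-,U)$. A finite disjoint union of smooth closed disks has a neighborhood basis of disk systems. So Recollection~\ref{rec:svk} and Lemma~\ref{lem:cofiltered} give $\Emb(k,U)\simeq\colim_DE_D(k)$, naturally in $k$. Therefore
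\[
  T(\Emb(-,U))\simeq\colim_{D\in\cD_1(U)}T(E_D).
\]
Now $E_D(k)$ is the disjoint union, over surjections $s\colon k\to\pi_0D$, of the products $\prod_i\Emb(s^{-1}(i),D_i)$. The category of pairs $(k,s)$ is equivalent to $\cF^{\pi_0D}$. Hence $T(E_D)\simeq\prod_iT(\Emb(-,D_i))$.

Each $D_i$ admits an orientation-preserving diffeomorphism to $\RR^2$. The inclusion $\EE_2^{\fr}(k)\to\Emb(k,\RR^2)$ is an equivalence, naturally in $k\in\cF$. So each factor is equivalent to $T(\EE_2^{\fr})$, which is acyclic by Theorem~\ref{thm:braided}. We conclude by Lemma~\ref{lem:global}.

The special cases follow from Smale's equivalence $\Diff^+(S^2)\simeq SO(3)$, and from the contractibility of the components of $\Diff^+_\partial(S)$ when $\chi(S)<0$ \cite{EE,ES}.
\end{proof}

\subsection{Failure of absorption without the Eckmann--Hilton argument}\label{sec:failure}
We used $n\geq2$ in Theorem~\ref{thm:absorb} to make $e$ central. The theorem is false without this hypothesis.

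\begin{example}
Take $\cP=\EE_1$ and $d=2$. Then $T(\EE_1)$ is the nerve of the category of planar binary forests, which is the classifying space of Thompson's group $F$ \cite{FL,Thu}. The proofs of Lemmas~\ref{lem:presentation} and \ref{lem:forest-dec} apply unchanged, so $T(\EE_1)$ is connected and decomposable. Its delooping is the cofiber of a self-map of $S^1$ of degree one, so its group completion is contractible. However, $H_1(F)\cong\ZZ^2$.
\end{example}

Nor does idempotence alone imply absorption.

\begin{example}
Let $A$ be a connected pointed space which is not acyclic, and give it the constant multiplication. This is a nonunital $\EE_\infty$-space with $\pi_0A=\{e\}$. Multiplication by $e$ is constant, so it is not a homology isomorphism. By Theorem~\ref{thm:absorb}, $A$ is not decomposable.
\end{example}

\begin{thebibliography}{ABFPW}
\bibitem[ABFPW]{ABFPW} J.~Aramayona, K.-U.~Bux, J.~Flechsig, N.~Petrosyan and X.~Wu, \emph{Asymptotic mapping class groups of Cantor manifolds and their finiteness properties}, Rev. Mat. Iberoam. 40 (2024).
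\bibitem[AC]{AC} J.~Aroca and M.~Cumplido, \emph{A new family of infinitely braided Thompson's groups}, J. Algebra 607 (2022).
\bibitem[AF]{AF} J.~Aramayona and L.~Funar, \emph{Asymptotic mapping class groups of closed surfaces punctured along Cantor sets}, Mosc. Math. J. 21 (2021).
\bibitem[Bri]{Bri} M.~Brin, \emph{The algebra of strand splitting. I. A braided version of Thompson's group $V$}, J. Group Theory 10 (2007).
\bibitem[CC]{CC} D.~Calegari and L.~Chen, \emph{Normal subgroups of big mapping class groups}, Trans. Amer. Math. Soc. Ser. B 9 (2022).
\bibitem[Deh]{Deh} P.~Dehornoy, \emph{The group of parenthesized braids}, Adv. Math. 205 (2006).
\bibitem[DK]{DK} W.~Dwyer and D.~Kan, \emph{Calculating simplicial localizations}, J. Pure Appl. Algebra 18 (1980).
\bibitem[EE]{EE} C.~Earle and J.~Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969).
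\bibitem[EK]{EK} R.~Edwards and R.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem[ES]{ES} C.~Earle and A.~Schatz, \emph{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. 4 (1970).
\bibitem[FK]{FK} L.~Funar and C.~Kapoudjian, \emph{On a universal mapping class group of genus zero}, Geom. Funct. Anal. 14 (2004).
\bibitem[FL]{FL} M.~Fiore and T.~Leinster, \emph{An abstract characterization of Thompson's group $F$}, Semigroup Forum 80 (2010).
\bibitem[GKRW]{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.
\bibitem[HA]{HA} J.~Lurie, \emph{Higher Algebra}, 2017.
\bibitem[Ham]{Ham} M.-E.~Hamstrom, \emph{Homotopy groups of the space of homeomorphisms on a $2$-manifold}, Illinois J. Math. 10 (1966).
\bibitem[Har]{Har} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).
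\bibitem[Kir]{Kir} R.~Kirby, \emph{Stable homeomorphisms and the annulus conjecture}, Ann. of Math. 89 (1969).
\bibitem[Kis]{Kis} J.~Kister, \emph{Microbundles are fibre bundles}, Ann. of Math. 80 (1964).
\bibitem[Li]{Li} X.~Li, \emph{Ample groupoids, topological full groups, algebraic $K$-theory spectra and infinite loop spaces}, Forum Math. Pi 13 (2025).
\bibitem[Mat]{Mat} J.~Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971).
\bibitem[May]{May} J.~P.~May, \emph{The Geometry of Iterated Loop Spaces}, Lecture Notes in Math. 271, Springer, 1972.
\bibitem[Moi]{Moi} E.~Moise, \emph{Geometric Topology in Dimensions 2 and 3}, Grad. Texts in Math. 47, Springer, 1977.
\bibitem[MS]{MS} D.~McDuff and G.~Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976).
\bibitem[PW]{PW} M.~Palmer and X.~Wu, \emph{On the homology of big mapping class groups}, J. Topol. 17 (2024).
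\bibitem[Qui]{Qui} F.~Quinn, \emph{Ends of maps. III. Dimensions 4 and 5}, J. Differential Geom. 17 (1982).
\bibitem[RW]{RW} O.~Randal-Williams, \emph{A chromatic approach to homological stability}, preprint, 2025.
\bibitem[Sie]{Sie} L.~Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972).
\bibitem[SkW]{SkW} R.~Skipper and X.~Wu, \emph{Homological stability for the ribbon Higman--Thompson groups}, preprint, 2021.
\bibitem[Ste]{Ste} N.~Stewart, \emph{On tensor products with equivariant commutative operads}, preprint, 2025.
\bibitem[SzW]{SzW} M.~Szymik and N.~Wahl, \emph{The homology of the Higman--Thompson groups}, Invent. Math. 216 (2019).
\bibitem[Tho]{Tho} R.~Thomason, \emph{Homotopy colimits in the category of small categories}, Math. Proc. Cambridge Philos. Soc. 85 (1979).
\bibitem[Thu]{Thu} W.~Thumann, \emph{Operad groups and their finiteness properties}, Adv. Math. 307 (2017).
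\bibitem[Yag1]{Yag} T.~Yagasaki, \emph{Homotopy types of homeomorphism groups of noncompact $2$-manifolds}, Topology Appl. 108 (2000).
\bibitem[Yag2]{Yag2} T.~Yagasaki, \emph{Homotopy types of diffeomorphism groups of noncompact $2$-manifolds}, preprint, 2001.
\end{thebibliography}

\end{document}
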